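\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\wcol}{wcol}
\DeclareMathOperator{\WReach}{WReach}
\DeclareMathOperator{\tw}{tw}
\newcommand{\Oh}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Apex}{\mathbf A}
\newcommand{\Tree}{\mathbf T}

\title{Tight bounds for weak coloring numbers in minor-closed graph classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the maximum $q$th weak coloring number in every proper minor-closed class of graphs up to a constant factor. Hodor, La, Micek, and Rambaud did so for classes excluding a planar graph, and left a gap of order $q$ for all other classes. For planar graphs the answer is $\Theta(q^3)$, which disproves a conjecture of Joret and Micek. For $K_t$-minor-free graphs it is $\Theta(q^{t-2})$. For $K_{s,t}$-minor-free graphs with $t\geq s\geq 3$ it is $\Theta(q^s)$, which confirms a conjecture of van den Heuvel and Wood.
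\end{abstract}

\maketitle

\section{Introduction}

Kierstead and Yang~\cite{KY} introduced weak coloring numbers as a distance version of degeneracy. By a theorem of Zhu~\cite{Zhu}, they characterize the classes of bounded expansion. Their growth rate also controls the running time of many algorithms on sparse graphs; see the survey of Siebertz~\cite{Sie}. This paper settles the growth rate in minor-closed classes. We begin with the two most studied cases.

Let $\sigma$ be an ordering of the vertices of a graph $G$. A vertex $v$ is \emph{weakly $q$-reachable} from $u$ if $v$ is the first vertex in $\sigma$ of some $u$--$v$ path with at most $q$ edges. We write $\WReach_q[G,\sigma,u]$ for the set of these vertices $v$. The \emph{$q$th weak coloring number} of $G$ is
\[
\wcol_q(G)=\min_\sigma\max_{u\in V(G)}|\WReach_q[G,\sigma,u]|.
\]
For a class $\cC$, let $\wcol_q(\cC)$ be the maximum of $\wcol_q(G)$ over $G\in\cC$.

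\begin{theorem}\label{thm:planar}
For every positive integer $q$, some planar graph $G$ satisfies $\wcol_q(G)\geq\lfloor q/51\rfloor^3$.
\end{theorem}

Thus the $\Oh(q^3)$ bound of van den Heuvel, Ossona de Mendez, Quiroz, Rabinovich, and Siebertz~\cite{HOQRS} is tight. The best earlier lower bound was $\Omega(q^2\log q)$, due to Joret and Micek~\cite{JM}, who conjectured that it gives the right order of magnitude.

\begin{theorem}\label{thm:Kt}
For every integer $t\geq3$ there is a constant $c$ such that $\wcol_q(G)\leq c\cdot q^{t-2}$ for every $K_t$-minor-free graph $G$ and every positive integer $q$.
\end{theorem}

This improves the $\Oh(q^{t-1})$ bound of~\cite{HOQRS}. It matches the lower bound given by the graphs of treewidth $t-2$ of Grohe, Kreutzer, Rabinovich, Siebertz, and Stavropoulos~\cite{GKRSS}, and so answers a question from~\cite{JM}.

For an arbitrary excluded minor, van den Heuvel and Wood~\cite{HW} bounded the exponent in terms of its vertex cover number, and Dujmovi\'c et al.~\cite{DHH} in terms of its treedepth. Hodor, La, Micek, and Rambaud~\cite{HLMR} then determined $\wcol_q(\cC)$ within a factor of $\Oh(q)$ for every proper minor-closed class $\cC$, and within a constant factor when $\cC$ excludes a planar graph. Their answer depends on which members of two sequences of classes, $(\cR_t)$ and $(\cS_t)$, are contained in $\cC$. We show that exactly one more sequence is needed. To define it, we let their construction act on a prescribed set of vertices.

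A \emph{pattern} is a nonnull graph in which some vertices are \emph{marked}, at least one in each component. We write $Y\leq Y'$ if $Y$ is a subgraph of $Y'$ and its marked vertices are marked in $Y'$. For a pattern $Y$ and integers $h\geq0$ and $d\geq1$, define a pattern $T_{h,d}(Y)$ with a marked \emph{root} as follows. For $h=0$ it consists of the root alone. For $h\geq1$, take $d$ disjoint copies of $Y$, join the root to all their marked vertices, and identify each of these marked vertices with the root of its own copy of $T_{h-1,d}(Y)$. For a class $\cY$ of patterns, let $\Tree(\cY)$ consist of the patterns $Y'$ with $Y'\leq T_{h,d}(Y)$ for some $Y\in\cY$ and some $h,d$. We start from three classes:
\begin{itemize}
\item $\cR_2$, the forests with all vertices marked;
\item $\cS_2$, the disjoint unions of paths with all vertices marked;
\item $\cD_3$, the \emph{disc patterns}, which can be drawn in the plane without crossings and with all marked vertices on the outer face.
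\end{itemize}
Then we set $\cR_{t+1}=\Tree(\cR_t)$, $\cS_{t+1}=\Tree(\cS_t)$, and $\cD_{t+1}=\Tree(\cD_t)$. For a class of graphs $\cC$, an inclusion such as $\cD_t\subseteq\cC$ refers to the underlying graphs. With the marks forgotten, $\cR_t$ and $\cS_t$ are the classes of~\cite{HLMR}, that is, the nonnull graphs $X$ with $\operatorname{rtd}_2(X)\leq t$ and $\operatorname{srtd}_2(X)\leq t$, respectively.

Our two main theorems are the following.

\begin{theorem}\label{thm:upper}
Let $\cC$ be a minor-closed class and let $t\geq3$.
\begin{enumerate}
\item[(i)] If $\cS_t\not\subseteq\cC$, then $\wcol_q(\cC)=\Oh(q^{t-2})$.
\item[(ii)] If $\cR_t\not\subseteq\cC$ and $\cD_t\not\subseteq\cC$, then $\wcol_q(\cC)=\Oh(q^{t-2}\log q)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lower}
For all integers $t\geq3$ and $q\geq1$, some $G\in\cD_t$ satisfies $\wcol_q(G)\geq\lfloor q/(t+47)\rfloor^{t-1}$.
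\end{theorem}

The corresponding bounds in~\cite[Theorem~1.3]{HLMR} have an extra factor of either $q$ or $\tw(G)+1$. Part (i) removes this factor altogether. Part (ii) removes it when $\cD_t\not\subseteq\cC$, and Theorem~\ref{thm:lower} shows that this hypothesis is necessary. A minor-closed class that excludes a path has bounded treedepth, and hence weak coloring numbers bounded independently of $q$. For all other classes we obtain the following.

\begin{corollary}\label{cor:general}
Let $\cC$ be a proper minor-closed class containing all paths, and let $t$ be the largest integer with $\cS_t\subseteq\cC$. Then
\[
\wcol_q(\cC)=\begin{cases}
\Theta(q^{t-1})&\text{if $\cR_t\subseteq\cC$, or if $t\geq3$ and $\cD_t\subseteq\cC$,}\\
\Theta(q^{t-2}\log q)&\text{otherwise.}
\end{cases}
\]
\end{corollary}

\begin{corollary}\label{cor:Kst}
For $t\geq s\geq3$, the maximum $q$th weak coloring number of $K_{s,t}$-minor-free graphs is $\Theta(q^s)$.
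\end{corollary}

Van den Heuvel and Wood~\cite{HW} conjectured this upper bound and proved it for $s=3$. Table~\ref{tab} compares our results with the earlier ones.

\begin{table}[ht]
\begin{tabular}{llll}
\toprule
Class & Earlier lower bound & Earlier upper bound & Growth rate\\
\midrule
planar; Euler genus $\leq g$ & $\Omega(q^2\log q)$ \cite{JM} & $\Oh(q^3)$ \cite{HOQRS} & $\Theta(q^3)$\\
no $K_t$ minor, $t\geq5$ & $\Omega(q^{t-2})$ \cite{GKRSS} & $\Oh(q^{t-1})$ \cite{HOQRS} & $\Theta(q^{t-2})$\\
no $K_{s,t}$ minor, $t\geq s\geq4$ & $\Omega(q^{s-1}\log q)$ \cite{JM} & $\Oh(q^s\log q)$ \cite{HLMR} & $\Theta(q^s)$\\
\bottomrule
\end{tabular}
\medskip
\caption{The maximum of $\wcol_q$ in some minor-closed classes.}\label{tab}
\end{table}

The lower bound comes from a tiling of the hyperbolic plane, in which a boundary vertex is forced to weakly reach $\Omega(q^2)$ vertices. The upper bounds use the induction of~\cite{HLMR} with a new base case. We show that excluding a disc pattern splits the base case into a part of bounded treewidth and a part that excludes a tree. The costs of these two parts add up, whereas the corresponding costs in~\cite{HLMR} are multiplied.

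The paper~\cite{HLMR} also treats centered chromatic numbers and fractional treedepth fragility rates. We do not improve its bounds for those two parameters, and there the gap of order $q$ remains.

\subsubsection*{Organization of the paper}
Section~\ref{sec:cor} derives the other statements above from Theorems~\ref{thm:upper} and~\ref{thm:lower}. Section~\ref{sec:prelim} collects notation and known results. Section~\ref{sec:frame} reduces Theorem~\ref{thm:upper} to an induction step and a base case, which are proved in Sections~\ref{sec:step} and~\ref{sec:base}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and is independent of Sections~\ref{sec:frame}--\ref{sec:base}.

\section{Proofs of the corollaries}\label{sec:cor}

For a pattern $Y$, let $\Apex(Y)$ be obtained by adding an unmarked vertex adjacent to all marked vertices. Every block of $T_{h,d}(Y)$ is a subgraph of $\Apex(Y)$. Hence the graphs in $\cD_4$ are planar, and Theorem~\ref{thm:planar} is the case $t=4$ of Theorem~\ref{thm:lower}. By induction, $K_t\in\cS_t$, so Theorem~\ref{thm:Kt} follows from Theorem~\ref{thm:upper}(i).

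\begin{proof}[Proof of Corollary~\ref{cor:general}]
The integer $t$ exists because $\cC$ excludes a complete graph. The constructions of~\cite{GKRSS,JM} give $\wcol_q(\cR_t)=\Omega(q^{t-1})$ and $\wcol_q(\cS_t)=\Omega(q^{t-2}\log q)$; see~\cite[Theorem~2.1]{HLMR}. Together with Theorem~\ref{thm:lower}, this gives all the lower bounds.

Since $\cS_{t+1}\not\subseteq\cC$, Theorem~\ref{thm:upper}(i) gives the upper bound in the first case. In the second case, Theorem~\ref{thm:upper}(ii) applies if $t\geq3$. If $t=2$, then $\cC$ excludes a forest, and so $\wcol_q(\cC)=\Oh(\log q)$ by~\cite[Corollary~1.5]{HLMR}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Kst}]
Every forest lies in $\cS_3$. Adding $s-1$ vertices to $K_{1,t}$ one at a time shows that $K_{s,t}\in\cS_{s+2}$, so Theorem~\ref{thm:upper}(i) gives the upper bound.

For the lower bound, it suffices to check that the graphs in $\cD_{s+1}$ have no $K_{s,s}$ minor. For $s=3$ they are planar. For $s>3$, a $K_{s,s}$ minor of $T_{h,d}(Y)$ with $Y\in\cD_s$ is a minor of one block, and hence of $\Apex(Y)$. Then $Y$ has a $K_{s-1,s-1}$ minor, contrary to the induction hypothesis.
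\end{proof}

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, connected graphs are nonnull, and logarithms are binary. We often identify a subgraph with its vertex set. The set $N_G(C)$ consists of the vertices outside $C$ with a neighbor in $C$. A \emph{geodesic} is a shortest path between its ends. We write $m\cdot Y$ for the disjoint union of $m$ copies of $Y$.

A set $I$ is \emph{linked to} a set $U$ if there are $|I|$ disjoint paths that start in $I$ and end in $U$. The sets linked to a fixed set $U$ are the independent sets of a matroid~\cite{Per}.

A \emph{model} of $Y$ in $G$ consists of disjoint connected \emph{branch sets} $B_y\subseteq V(G)$ for $y\in V(Y)$, with an edge between $B_y$ and $B_z$ whenever $yz\in E(Y)$. If $G$ is connected, the branch sets can be enlarged to cover $V(G)$.

Throughout, $\cF$ is a family of connected subgraphs of $G$, and a \emph{hitting set} of $\cF$ is a set of vertices meeting all its members. When we pass to a subgraph, we keep the members contained in it. A model of a pattern is \emph{$\cF$-rich} if the branch set of every marked vertex contains a member of $\cF$. For fully marked patterns this is the notion from~\cite{HLMR}, from which we also take the next two definitions.

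Let $S\subseteq V(G)$ and let $\sigma$ be an ordering of $S$. A vertex $v\in S$ is \emph{weakly $q$-reachable} from $u\in V(G)$ if some $u$--$v$ path $P$ with at most $q$ edges has $v=\min_\sigma(P\cap S)$. Let $\wcol_q(G,S)$ be the minimum over $\sigma$ of the largest number of vertices weakly $q$-reachable from one vertex of $G$. Thus $\wcol_q(G,V(G))=\wcol_q(G)$. Moreover:
\begin{enumerate}
\item[(w1)] $\wcol_q(G,S)$ is the maximum of $\wcol_q(C,S\cap C)$ over the components $C$ of $G$.
\item[(w2)] $\wcol_q(G,S_1\cup S_2)\leq\wcol_q(G,S_1)+\wcol_q(G-S_1,S_2)$ for disjoint $S_1,S_2$.
\item[(w3)] If $S$ is a union of $j$ geodesics of $G$, then $\wcol_q(G,S)\leq j(2q+1)$.
\end{enumerate}
For (w2), put $S_1$ first. For (w3), note that a geodesic has at most $2q+1$ vertices within distance $q$ of a given vertex.

A set $S$ is \emph{$\alpha$-cohesive} in $G$ if, for every component $C$ of $G-S$, the set $N_G(C)$ meets at most $\alpha$ components of $G-C$. This can be checked in each component of $G$ separately, and a connected set is $1$-cohesive. Also:
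\begin{enumerate}
\item[(w4)] If $S_1$ is $\alpha_1$-cohesive in $G$ and $S_2$ is $\alpha_2$-cohesive in $G-S_1$, then $S_1\cup S_2$ is $(\alpha_1+\alpha_2)$-cohesive in $G$.
\end{enumerate}
Indeed, let $C$ be a component of $G-S_1-S_2$, contained in the component $C_1$ of $G-S_1$. Then $N_G(C)\subseteq N_G(C_1)\cup N_{G-S_1}(C)$, and the components of $G-C_1$ and of $G-S_1-C$ are connected subgraphs of $G-C$.

We use three known results. The first is a consequence of a lemma of Dujmovi\'c et al.~\cite{DHH}.

\begin{lemma}[{\cite[Corollary~10.8]{HLMR}}]\label{lem:helly}
For all $k,d$ there is $c$ with the following property. If $G$ is connected and $K_k$-minor-free, and $\cF$ is nonempty and has no $d$ disjoint members, then $\cF$ has a connected hitting set $S$ with $\wcol_q(G,S)\leq cq$ for all $q\geq1$.
\end{lemma}

The second is the case $t=3$ of the inductive statements proved in~\cite[Section~10.1]{HLMR}. It holds for any marking of $X$, since a model that is rich at all vertices is rich at the marked ones.

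\begin{theorem}[\cite{HLMR}]\label{thm:tw}
For all $k$ and $X\in\cR_3$ there is $c$ with the following property. If $G$ is $K_k$-minor-free and has no $\cF$-rich model of $X$, then for every $q\geq1$ the family $\cF$ has a $c$-cohesive hitting set $S$ with
\[
\wcol_q(G,S)\leq c\,(\tw(G)+2)\,q\log(q+1).
\]
If $X\in\cS_3$, then the factor $\log(q+1)$ can be omitted.
\end{theorem}

A \emph{partial tree decomposition} of $G$ is a tree decomposition of an induced subgraph $G[V_0]$ such that the neighborhood of each component of $G-V_0$ lies in a bag. We call these components its \emph{leftovers}. The third result is based on the rooted grid theorem of Marx, Seymour, and Wollan~\cite{MSW}.

\begin{theorem}[{\cite[Theorem~8]{Apex}}]\label{thm:grid}
For every plane graph $Y$ there is an integer $a\geq1$ such that the following holds for every graph $G$ and every $R\subseteq V(G)$. Either $G$ has a model of $Y$ in which the branch sets of all vertices on the outer face meet $R$, or $G$ has a partial tree decomposition with bags of size at most $a$ that cover $R$.
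\end{theorem}

In the second case, the usual argument of orienting each tree edge towards its heavier side gives a bag $Z$ such that every component of $G-Z$ contains at most $|R|/2$ vertices of $R$.

\section{The framework}\label{sec:frame}

Fix a positive integer $k$. We consider functions $g$ with $g(q)\geq q$, and we often denote them by their values. A finite set $\cP$ of patterns is \emph{$g$-bounded} if there is a constant $c$ with the following property:
\begin{quote}
Whenever a $K_k$-minor-free graph $G$ has no $\cF$-rich model of any pattern in $\cP$, and $q\geq1$, the family $\cF$ has a $c$-cohesive hitting set $S$ with $\wcol_q(G,S)\leq c\,g(q)$.
\end{quote}
A $g$-bounded set remains $g$-bounded if we add a pattern to it, or replace one of its patterns $Y'$ by a pattern $Y\leq Y'$.

\begin{theorem}[Induction step]\label{thm:step}
Let $X$ and $Y$ be patterns such that $\{m\cdot X,\,m'\cdot Y\}$ is $g$-bounded for all $m,m'\geq1$. Then $\{T_{h,d}(X),T_{h',d'}(Y)\}$ is $q\,g(q)$-bounded for all $h,d,h',d'$.
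\end{theorem}

\begin{theorem}[Base case]\label{thm:base}
If $X\in\cS_3$, then $\{X\}$ is $q$-bounded. If $X\in\cR_3$ and $Y\in\cD_3$, then $\{X,Y\}$ is $q\log(q+1)$-bounded.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Each of the classes $\cR_t,\cS_t,\cD_t$ is closed under $Y\mapsto m\cdot Y$, because $m\cdot T_{h,d}(Y)\leq T_{h+1,d+m}(Y)$. So Theorems~\ref{thm:step} and~\ref{thm:base} give the following by induction on $t\geq3$, for every $k$. The set $\{X\}$ is $q^{t-2}$-bounded for all $X\in\cS_t$, and $\{X,Y\}$ is $q^{t-2}\log(q+1)$-bounded for all $X\in\cR_t$ and $Y\in\cD_t$. For the first statement we use Theorem~\ref{thm:step} with $Y=X$.

Choose $X$, and $Y$ in case (ii), with underlying graphs outside $\cC$, and take $k=|V(X)|$. For $G\in\cC$, let $\cF$ consist of all one-vertex subgraphs. Its only hitting set is $V(G)$, and the bounds follow.
\end{proof}

\section{Proof of the induction step}\label{sec:step}

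We follow the two steps of~\cite[Theorems~4.3 and~4.4]{HLMR}, adapted to marked vertices and to several excluded patterns. Since $g(q)\geq q$, we can afford to add geodesics, and this takes the place of the coloring elimination property used there.

\begin{lemma}\label{lem:one}
If $\cP$ is $g$-bounded, then the sets $S$ in the definition can be chosen $1$-cohesive.
\end{lemma}

\begin{proof}
Let $S$ be $c$-cohesive. In each component $C$ of $G-S$, choose vertices $v_1,\dots,v_j$ with $j\leq c$ such that every component of $G-C$ meeting $N_G(C)$ contains a neighbor of one of them. For each $i$, add to $S$ a $v_1$--$v_i$ geodesic of $C$. These geodesics and these components of $G-C$ together form a connected subgraph. It avoids each remaining component $C'\subseteq C$ and contains $N_G(C')$. By (w1)--(w3), the value of $\wcol_q(G,S)$ grows by at most $c(2q+1)\leq3c\,g(q)$.
\end{proof}

\begin{lemma}\label{lem:apex}
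If $\cP$ is $g$-bounded, then $\{\Apex(Y)\mid Y\in\cP\}$ is $q\,g(q)$-bounded.
\end{lemma}

\begin{proof}
Let $G$ be $K_k$-minor-free, with no $\cF$-rich model of $\Apex(Y)$ for any $Y\in\cP$. By (w1), we may assume that $G$ is connected. Call a connected induced subgraph $C$ \emph{active} if it contains a member of $\cF$ and $G-C$ is connected.

For active $C$, let $\cF_C$ consist of the connected subgraphs of $C$ that contain a member of $\cF$ and have a neighbor in $G-C$. An $\cF_C$-rich model of $Y$ in $C$, together with the branch set $G-C$, would be an $\cF$-rich model of $\Apex(Y)$. So Lemma~\ref{lem:one} gives a hitting set $S_C\subseteq C$ of $\cF_C$ that is $1$-cohesive in $C$ and satisfies $\wcol_q(C,S_C)\leq c\,g(q)$. It is nonempty, since $C\in\cF_C$.

The \emph{children} of $C$ are the components of $C-S_C$ that contain a member of $\cF$. A child $C'$ is not in $\cF_C$, so $N_G(C')=N_C(C')\subseteq S_C$. This set lies in one component of $C-C'$, and every component of $G-C'$ meets it. Hence $C'$ is active.

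Fix a vertex $r$. The components of $G-r$ that contain a member of $\cF$ are active. Starting from them and repeatedly taking children, we obtain a finite rooted forest of active subgraphs. Let $S$ be the union of $\{r\}$ and the sets $S_C$ over this forest. Then $S$ is a hitting set of $\cF$. Each component $C'$ of $G-S$ is a component of $G-r$ or of some $C-S_C$. In the latter case its neighbors lie in $G-C$ and in one component of $C-C'$. So $S$ is $2$-cohesive.

Order $S$ with $r$ first, followed by the sets $S_C$, each in an optimal order, with ancestors before descendants. Suppose that a path $P$ shows that $v\in S_C$ is weakly $q$-reachable from $u$. All of $N_G(C)$ precedes $v$, so $P\subseteq C$. Hence $u\in C$, and at most $c\,g(q)$ vertices of $S_C$ are weakly $q$-reachable from $u$. The subgraphs in the forest that contain $u$ form a chain $C_1\supset\dots\supset C_j$. If $C=C_i$, then $P$ leaves each of $C_{i+1},\dots,C_j$. It therefore meets the disjoint sets $S_{C_i},\dots,S_{C_{j-1}}$, none of which contains $u$. So $j-i\leq q$, and $\wcol_q(G,S)\leq1+(q+1)\,c\,g(q)$.
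\end{proof}

\begin{lemma}\label{lem:tree}
If $\cP\cup\{\Apex(m\cdot Y)\}$ is $g$-bounded for all $m\geq1$, then $\cP\cup\{T_{h,d}(Y)\}$ is $g$-bounded for all $h,d$.
\end{lemma}

\begin{proof}
We use induction on $h$. Let $G$ be $K_k$-minor-free, with no $\cF$-rich model of a pattern in $\cP\cup\{T_{h,d}(Y)\}$. If $h=0$, then $\cF$ is empty and we take $S=\emptyset$. Let $h\geq1$, put $n=|V(Y)|$, and let $\cF'$ consist of the connected subgraphs that contain an $\cF$-rich model of $T'=T_{h-1,d+n}(Y)$. Every $\cF'$-rich model is $\cF$-rich.

Suppose that $(B_y)$ is an $\cF'$-rich model of $\Apex((d+1)\cdot Y)$. Fix an edge of $G$ for each edge of this pattern. Let $y$ be a marked vertex in one of the first $d$ copies of $Y$. At most $n$ vertices of $B_y$ are ends of the fixed edges. Take an $\cF$-rich model of $T'$ whose branch sets cover $B_y$. If $h\geq2$, then $T'$ consists of its root and $d+n$ branches, each being a copy of $Y$ with everything attached to it. Merge into the branch set of the root all branches that contain an end of a fixed edge. At least $d$ branches remain. Thus, for every $h\geq1$, the set $B_y$ contains an $\cF$-rich model of $T_{h-1,d}(Y)$ whose root branch set contains all these ends.

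Do this for every such $y$, and merge one marked branch set of the last copy of $Y$ into the branch set of the added vertex. The result is an $\cF$-rich model of $T_{h,d}(Y)$, a contradiction.

The hypothesis now gives an $\Oh(1)$-cohesive hitting set $S_1$ of $\cF'$ with $\wcol_q(G,S_1)=\Oh(g(q))$. As $T'$ is connected, $G-S_1$ has no $\cF$-rich model of $T'$. Apply the induction hypothesis in $G-S_1$, and combine the two sets by (w2) and (w4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
By Lemma~\ref{lem:apex}, the set $\{\Apex(m\cdot X),\Apex(m'\cdot Y)\}$ is $q\,g(q)$-bounded for all $m,m'$. Apply Lemma~\ref{lem:tree} first to $X$ and then to $Y$.
\end{proof}

\section{The base case}\label{sec:base}

\subsection{Excluding a forest}
The following lemma saves a factor of $\log q$ over the corresponding bound in~\cite{HLMR}. Here $K_1$ and $K_3$ are fully marked.

\begin{lemma}\label{lem:forest}
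The set $\{T_{h,d}(K_1)\}$ is $q$-bounded for all $h,d$.
\end{lemma}

\begin{proof}
Let $\Sigma_d=\Apex(d\cdot K_1)$ be the star with $d$ marked leaves and an unmarked center. By Lemma~\ref{lem:tree}, it suffices to show that $\{\Sigma_d\}$ is $q$-bounded for every $d\geq3$.

We first show that $\{\Sigma_3,K_3\}$ is $q$-bounded. Let $G$ be connected and $K_k$-minor-free, with no $\cF$-rich model of either pattern. Fix a vertex $r$. For $F\in\cF$ with $r\notin F$, let $D(F)$ be the set of vertices outside the component of $G-F$ that contains $r$. This set is connected and contains $F$.

Suppose that $D(F_1),D(F_2),D(F_3)$ are pairwise disjoint. For $\{i,j,l\}=\{1,2,3\}$, both $F_j$ and $F_l$ lie in the component of $G-F_i$ containing $r$. So they are joined by a path $P_i$ whose interior avoids $F_1\cup F_2\cup F_3$. If two of these interiors meet, their union is the center of an $\cF$-rich model of $\Sigma_3$. Otherwise the three paths give an $\cF$-rich model of $K_3$. Both outcomes are impossible.

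Lemma~\ref{lem:helly}, applied to the sets $D(F)$ and $\{r\}$, gives a connected set $S$ that contains $r$, meets every $D(F)$, and has $\wcol_q(G,S)=\Oh(q)$. A connected set that contains $r$ and meets $D(F)$ must meet $F$. So $S$ is a hitting set of $\cF$, as required.

Next we use a doubling argument, similar to the one for paths in~\cite[Theorem~8.2]{HLMR}. Let $Y$ be a connected pattern, and suppose that two disjoint $\cF$-rich models of $Y$ in a connected graph always yield an $\cF$-rich model of $Y'$. If $\{Y,Y'\}$ is $q$-bounded, then so is $\{Y'\}$. Indeed, in a connected graph with no $\cF$-rich model of $Y'$, the connected subgraphs containing an $\cF$-rich model of $Y$ pairwise intersect. Hit them by Lemma~\ref{lem:helly}, apply the assumption to the remaining graph, and use (w2) and (w4).

Two disjoint rich models of $K_3$ joined by a path yield a rich model of $\Sigma_3$. Hence $\{\Sigma_3\}$ is $q$-bounded. For $d\geq4$, join two disjoint rich models of $\Sigma_{d-1}$ by a path whose interior avoids both. Merge this path, the branch sets of its ends, and the two centers. The resulting star has at least $2(d-2)\geq d$ rich leaves. The lemma follows by induction on $d$.
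\end{proof}

\subsection{Excluding a disc pattern}
Let $\Lambda_M$ be the complete ternary tree with $M$ edges on each root-to-leaf path, with its leaves marked. Note that $\Lambda_M\leq T_{M,3}(K_1)$. We use a version of the standard lower bound on the pathwidth of this tree.

\begin{lemma}\label{lem:ternary}
For $M\geq1$, every ordering of the leaves of $\Lambda_M$ can be cut into an initial and a final segment that are joined by $M$ disjoint paths.
\end{lemma}

\begin{proof}
The case $M=1$ is clear. For $M>1$, each of the three subtrees below the root has a cut crossed by $M-1$ disjoint paths in that subtree. Take the middle one of these three cuts. One of the other two subtrees has a leaf before it, and the other has a leaf after it. The path between these two leaves avoids the middle subtree.
\end{proof}

A \emph{separation} of $G$ is a pair $(V_1,V_2)$ with $V_1\cup V_2=V(G)$ and no edge between $V_1-V_2$ and $V_2-V_1$. A set $U$ is \emph{well-linked} if every separation satisfies $|V_1\cap V_2|\geq\min\{|U\cap V_1|,|U\cap V_2|\}$. The next lemma is the key to the upper bounds.

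\begin{lemma}\label{lem:key}
For every $Y\in\cD_3$ there are positive integers $M$ and $w$ with the following property. Suppose that $G$ has no $\cF$-rich model of $Y$, and that $U\subseteq V(G)$ is well-linked with $|U|=3w+1$. Then there are a set $Z$ with $|Z|\leq w$ and a component $K$ of $G-Z$ such that $|U-K|\leq w$ and $K$ has no $\cF$-rich model of $\Lambda_M$.
\end{lemma}

\begin{proof}
Let $a$ be given by Theorem~\ref{thm:grid} for a drawing of $Y$ with its marked vertices on the outer face. Put
\[
M=2a+1,\quad N=3^M,\quad \theta=MN^N,\quad m=4a\theta+1,\quad w=m(\theta+1).
\]
Since $G$ has no $\cF$-rich model of $Y$, Theorem~\ref{thm:grid} and the remark after it imply the following.
\begin{enumerate}
\item[$(*)$] Let $G'$ arise from $G$ by contracting $n$ disjoint connected sets, each containing a member of $\cF$. Then there is $Z'\subseteq V(G')$ with $|Z'|\leq a$ such that every component of $G'-Z'$ contains at most $n/2$ of the contracted vertices.
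\end{enumerate}

Let $|Z|\leq w$. Start with the separation $(Z,V(G))$ and move the components of $G-Z$ to the first side one at a time. Stop when the first side has more than $|Z|$ vertices of $U$. The second side then has at most $|Z|$. So the last component moved, which we call $\beta(Z)$, has at least $|U|-2|Z|>|Z|$ vertices of $U$. Applying well-linkedness to the separation $(\beta(Z)\cup Z,\,V(G)-\beta(Z))$ gives
\begin{equation}\label{eq:big}
|U-\beta(Z)|\leq|Z|.
\end{equation}
In particular, $\beta(Z)$ is the unique component containing more than half of $U$, and $Z_1\subseteq Z_2$ implies $\beta(Z_2)\subseteq\beta(Z_1)$.

Call $F\in\cF$ \emph{loose} if it is disjoint from $\beta(Z_F)$ for some set $Z_F$ with $|Z_F|\leq\theta$.

\smallskip\noindent\textbf{Claim.} \emph{For some $Z$ with $|Z|\leq w$, the component $\beta(Z)$ contains no loose member.}
\smallskip

Suppose not. We choose disjoint loose members $F_1,\dots,F_m$ and vertices $y_i\in F_i$ such that $\{y_1,\dots,y_m\}$ is linked to $U$. Assume that $j<m$ of them have been chosen. Let $Z_0=Z_{F_1}\cup\dots\cup Z_{F_j}$, and let $L$ be the union of the loose members contained in $\beta(Z_0)$. These members avoid $F_1,\dots,F_j$. If $|Z|\leq j$, then $|Z_0\cup Z|\leq w$, so $\beta(Z_0\cup Z)$ meets both $L$ and $U$. By Menger's theorem, some $j+1$ vertices of $L$ are linked to $U$. By matroid augmentation, there is $y_{j+1}\in L$ such that $\{y_1,\dots,y_{j+1}\}$ is linked to $U$. Let $F_{j+1}\subseteq\beta(Z_0)$ be a loose member containing it.

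Contract $F_1,\dots,F_m$ and take $Z'$ from $(*)$. Obtain $Z\subseteq V(G)$ from $Z'$ by replacing each contracted $F_i$ in $Z'$ with the set $Z_{F_i}$. Then $|Z|\leq a\theta$, and the image of $\beta(Z)$ in $G'$ is connected and avoids $Z'$. Of the $m$ disjoint paths from $y_1,\dots,y_m$ to $U$, at most $|Z|$ meet $Z$, and by~\eqref{eq:big} at most $|Z|$ end outside $\beta(Z)$. The others lie in $\beta(Z)$. So one component of $G'-Z'$ contains at least $m-2a\theta>m/2$ contracted vertices. This contradiction proves the claim.

\smallskip
Let $K=\beta(Z)$ be given by the claim, and suppose that $K$ has an $\cF$-rich model of $\Lambda_M$. Let $A$ be the branch set of a leaf. It contains a member that is not loose, so it meets $\beta(Z_1)$ whenever $|Z_1|\leq\theta$. It follows that every $I\subseteq U$ with $|I|\leq\theta$ is linked to $A$. Indeed, if $|Z_1|<|I|$, then $\beta(Z_1)$ meets $A$, and it meets $I$ by~\eqref{eq:big}. So Menger's theorem applies.

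We now order the branch sets of the $N$ leaves as $A_1,\dots,A_N$. Start with any $I_0\subseteq U$ of size $\theta$. In step $i$, link $I_{i-1}$ to one of the leaf branch sets not yet listed, and stop each path at its first vertex in any unlisted leaf branch set. At least $|I_{i-1}|/N$ paths end in the same one. Call it $A_i$, and let $I_i$ be the set of starting vertices of these paths. The final set $I=I_N$ satisfies $|I|\geq M$, and
\begin{equation}\label{eq:link}
\text{$I$ is linked to $A_j$ by paths avoiding $A_{j+1},\dots,A_N$, for every $j$.}
\end{equation}

By Lemma~\ref{lem:ternary}, there are an index $i$ and $M$ disjoint paths in $\Lambda_M$, each joining an \emph{early} leaf, of index at most $i$, to a \emph{late} leaf, of index greater than $i$. Contract the branch sets of the $M$ late ends, and take $Z'$ from $(*)$. The branch sets along the $M$ paths form $M$ disjoint connected subgraphs of $G'$. At least $M-a>M/2$ of them avoid $Z'$.

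Consider one that does, and let $A_j$ be the branch set of its early end. The paths in~\eqref{eq:link} avoid all contracted sets, and at most $a$ of them meet $Z'$. So the component of $G'-Z'$ containing this subgraph has at least $|I|-a>|I|/2$ vertices of $I$. Hence all the subgraphs that avoid $Z'$ lie in the same component. That component contains more than $M/2$ contracted vertices, contrary to $(*)$.
\end{proof}

The standard construction of a tree decomposition from well-linked sets now gives a global statement.

\begin{lemma}\label{lem:decomp}
For every $Y\in\cD_3$ there are $M$ and $b$ such that every graph with no $\cF$-rich model of $Y$ has a partial tree decomposition with bags of size at most $b$, in which no leftover has an $\cF$-rich model of $\Lambda_M$.
\end{lemma}

\begin{proof}
Take $M$ and $w$ from Lemma~\ref{lem:key}, and let $W=3w+1$ and $b=2W$. We prove by induction on $|V(G)|$ that any given set $U$ with $|U|\leq W$ can be required to lie in a bag. If $|V(G)|\leq W$, one bag suffices. Otherwise enlarge $U$ to size $W$.

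Suppose that $U$ is not well-linked, as witnessed by $(V_1,V_2)$. For $i\in\{1,2\}$, we have $V_i\neq V(G)$, and the set $U_i=(U\cap V_i)\cup(V_1\cap V_2)$ has fewer than $W$ vertices. Apply induction to $G[V_i]$ and $U_i$. Join the bags containing $U_1$ and $U_2$ to a new bag $U\cup(V_1\cap V_2)$.

If $U$ is well-linked, take $Z$ and $K$ from Lemma~\ref{lem:key}. Apply induction to $G-K$ and the set $Z\cup(U-K)$, which has at most $2w$ vertices. Join a bag containing this set to a new bag $Z\cup U$. The new leftovers are the components of $K-U$, and their neighborhoods lie in the new bag.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:base}}
If $X\in\cS_3$, then $X$ is outerplanar and hence a disc pattern. In this case put $Y=X$ and $g(q)=q$. In the other case put $g(q)=q\log(q+1)$. Let $G$ be $K_k$-minor-free, with no $\cF$-rich model of $X$ or $Y$. All implicit constants below depend only on $k$, $X$, and $Y$.

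Take the decomposition from Lemma~\ref{lem:decomp}, and let $V_0$ be the union of its bags. Let $\cF_1$ consist of the connected subgraphs containing an $\cF$-rich model of $\Lambda_M$. Every member of $\cF_1$ meets $V_0$. It suffices to find an $\Oh(1)$-cohesive hitting set $S$ of $\cF_1$ with $\wcol_q(G,S)=\Oh(g(q))$. Then Lemma~\ref{lem:forest} applies to $G-S$, and (w2) and (w4) finish the proof.

Obtain $G'$ by contracting each leftover $K$ to a vertex $x_K$. Then $G'$ is $K_k$-minor-free and $\tw(G')\leq b$. Let $\cF'$ consist of the images of the members of $\cF_1$. An $\cF'$-rich model of $X$ in $G'$ would lift to an $\cF$-rich model in $G$. So Theorem~\ref{thm:tw} gives a $c$-cohesive hitting set $S'$ of $\cF'$, with $c=\Oh(1)$, and an ordering $\sigma'$ of $S'$ witnessing $\wcol_{q+1}(G',S')=\Oh(g(q))$. Let
\[
S=(S'\cap V_0)\cup\bigcup_{x_K\in S'}N_G(K).
\]
A member of $\cF_1$ that meets a leftover $K$ also meets $N_G(K)$. Hence $S$ is a hitting set of $\cF_1$.

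We check that $S$ is $\max\{b,c\}$-cohesive. Let $C$ be a component of $G-S$. If $C$ meets a leftover $K$ with $x_K\in S'$, then $C=K$ and $|N_G(C)|\leq b$. Otherwise the image of $C$ lies in a component $C'$ of $G'-S'$. Let $v\in N_G(C)$. If $v\in S'$, then $v\in N_{G'}(C')$. If not, then $v\in C'$ and $v$ is adjacent to some $x_K\in S'$, which therefore lies in $N_{G'}(C')$. So $v$ lies in, or is adjacent to, the preimage of one of the at most $c$ components of $G'-C'$ that meet $N_{G'}(C')$. These preimages are connected and avoid $C$, as required.

It remains to order $S$. For $v\in S$, let $f(v)$ be the first vertex of $S'$ in $\sigma'$ that is either $v$ itself or a contracted vertex adjacent to $v$. Each vertex has at most $b$ preimages under $f$. Order $S$ by the values of $f$, breaking ties arbitrarily.

Suppose that a path $P$ shows that $v$ is weakly $q$-reachable from $u$. The image of $P$, extended to $f(v)$ if necessary, is a walk in $G'$ of length at most $q+1$. Let $y\in S'$ lie on the image of $P$. Then $P$ contains a vertex $v'\in S$ with $f(v')\leq_{\sigma'}y$. Indeed, take $v'=y$ if $y\in V_0$, and $v'\in N_G(K)$ if $y=x_K$. As $f(v)\leq_{\sigma'}f(v')$, the vertex $f(v)$ is weakly $(q+1)$-reachable from the image of $u$. Therefore
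\[
\wcol_q(G,S)\leq b\cdot\wcol_{q+1}(G',S')=\Oh(g(q)).\qquad\qed
\]

\section{Lower bounds}\label{sec:lower}

Call a pattern $Y$ \emph{$(r,n)$-heavy} if for every ordering $\sigma$ of its vertices, some marked vertex $u$ satisfies $|\WReach_r[Y,\sigma,u]|\geq n$.

Let $H_n$ be the graph whose vertices are the binary strings of length at most $n$. Each string of length less than $n$ is adjacent to its two one-letter extensions, called its \emph{children}. The strings of each length form a path, called a \emph{row}, in lexicographic order. We mark the last row. This graph is a finite piece of the well-known binary tiling of the hyperbolic plane. In its natural drawing, the last row is on the outer face and every inner face has length at most $4$. Thus $H_n\in\cD_3$. It has maximum degree at most $5$ and diameter at most $2n$.

We first show that deleting few vertices creates only short detours. The cycle space argument is the one Tim\'ar~\cite{Tim} used for the connectivity of boundaries.

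\begin{lemma}\label{lem:detour}
For every $Z\subseteq V(H_n)$, every component of $H_n-Z$ has diameter at most $2n+20|Z|$.
\end{lemma}

\begin{proof}
Let $u\neq v$ be joined by a path $Q$ in $H_n-Z$, and let $P$ be a $u$--$v$ path in $H_n$ with at most $2n$ edges. We add edge sets modulo $2$. All degrees in $P+Q$ are even, so $P+Q$ is a sum of boundaries of inner faces. Write it as $E_0+E_1$, where $E_1$ is the sum of those boundaries that meet $Z$, and $E_0$ is the sum of the others. At most $5|Z|$ faces meet $Z$, so $P+E_1$ has at most $2n+20|Z|$ edges. None of them is incident with $Z$, because $P+E_1=Q+E_0$. The vertices of odd degree in this edge set are $u$ and $v$, so it contains a $u$--$v$ path.
\end{proof}

\begin{lemma}\label{lem:heavy}
For every $m\geq1$, the pattern $H_{5m}$ is $(50m,m^2)$-heavy.
\end{lemma}

\begin{proof}
For a string $v$ of length $|v|\leq m$, let $H^v$ be the subgraph induced by the strings with prefix $v$. It is isomorphic to $H_{5m-|v|}$. Its \emph{low rows} are its $2m+1$ rows of strings of length at least $3m$. Its \emph{columns} are the paths $x,x0,x00,\dots$ from a string $x\in H^v$ of length $3m$ to the last row. There are at least $2^{2m}\geq2m+1$ columns. They are disjoint, and each meets every low row.

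Let $Z\subseteq H^v$ with $|Z|\leq2m$. Some low row and some column avoid $Z$. Hence all low rows avoiding $Z$ lie in one component of $H^v-Z$, which we denote by $C(v,Z)$. This component contains a marked vertex, namely the end of that column. If $Z\subseteq Z'\subseteq H^v$ with $|Z'|\leq2m$, and if $v'$ is a child of $v$ with $|v'|\leq m$, then
\begin{equation}\label{eq:nested}
C(v,Z')\subseteq C(v,Z)\qquad\text{and}\qquad C(v',Z\cap H^{v'})\subseteq C(v,Z).
\end{equation}
In both cases the left side is a connected subgraph of $H^v-Z$ that meets a low row of $H^v$ avoiding $Z$.

Fix an ordering $\sigma$ of $H_{5m}$. Start with the empty string $v$ and with $Z=\emptyset$, and perform $m$ rounds. At the start of each round we will have $|Z|\leq m$. A round consists of two steps.
\begin{enumerate}
\item[(1)] Repeat $m$ times: \emph{select} the first vertex of $C(v,Z)$ in $\sigma$, and add it to $Z$.
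\item[(2)] Now $|Z|\leq2m$, so some child $v'$ of $v$ satisfies $|Z\cap H^{v'}|\leq m$. Replace $(v,Z)$ by $(v',Z\cap H^{v'})$.
\end{enumerate}
By~\eqref{eq:nested}, the components $C(v,Z)$ form a decreasing sequence. Each selected vertex is missing from all later components, so the $m^2$ selected vertices are distinct.

Let $u$ be a marked vertex of the last component. A selected vertex $x$ is the first vertex of a component $C(v,Z)$ that contains $u$. By Lemma~\ref{lem:detour} applied to $H^v$, this component has a $u$--$x$ path of length at most $10m+20\cdot2m=50m$. So $x\in\WReach_{50m}[H_{5m},\sigma,u]$.
\end{proof}

The last lemma is the argument of Grohe et al.~\cite{GKRSS}, also used in~\cite{JM,HLMR}. We observe that it needs edges only to the marked vertices, which is what preserves planarity.

\begin{lemma}\label{lem:lift}
If $Y$ is $(r,n)$-heavy and $h,n\geq1$, then $T_{h,hn}(Y)$ is $(r+h,hn)$-heavy.
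\end{lemma}

\begin{proof}
Put the root of $G=T_{h,hn}(Y)$ at level $0$, and put the $hn$ copies of $Y$ attached to a marked vertex of level $j$ at level $j+1$. Let $G_j$ be induced by the levels $0,\dots,j$. Fix an ordering $\sigma$, and suppose that no marked vertex weakly $(r+h)$-reaches $hn$ vertices. We find marked vertices $u_0,\dots,u_h$, with $u_j$ at level $j$, such that
\[
|\WReach_{r+j}[G_j,\sigma,u_j]|\geq jn.
\]
For $j=h$ this is a contradiction.

Let $u_0$ be the root, and suppose that $u_j$ has been found for some $j<h$. In each copy of $Y$ attached to $u_j$, choose a marked vertex $u$ that weakly $r$-reaches at least $n$ vertices within that copy. If $u$ precedes $u_j$, then $u$ is weakly $1$-reachable from $u_j$. This cannot happen for all $hn$ copies, so some such $u$ comes after $u_j$. In $G_{j+1}$, this vertex $u$ weakly $(r+j+1)$-reaches all of $\WReach_{r+j}[G_j,\sigma,u_j]$, as well as $n$ vertices of its own copy. Take $u_{j+1}=u$.
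\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $m=\lfloor q/(t+47)\rfloor$. We may assume that $m\geq1$. Start with $H_{5m}\in\cD_3$, which is $(50m,m^2)$-heavy by Lemma~\ref{lem:heavy}, and apply Lemma~\ref{lem:lift} with $h=m$ a total of $t-3$ times. The result is a $((t+47)m,\,m^{t-1})$-heavy pattern $G\in\cD_t$. Hence $\wcol_q(G)\geq m^{t-1}$.
\end{proof}

\end{document}
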